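\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheoremstyle{my}{1.5em}{0.5em}{\em}{}{\sc}{.}{0.5em}{}
\theoremstyle{my}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ind}{\mathrm{ind}}
\renewcommand{\o}{\omega}
\numberwithin{equation}{section}
\renewcommand{\subsection}{\par\medskip\noindent\refstepcounter{subsection}{\bf
(\arabic{section}\alph{subsection}) }}

\begin{document}
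\title{Floer homology and the symplectic cone \\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Fix a closed symplectic manifold $(M,\o)$ of dimension $2n$, and
consider all forms which can be joined to $\o$ by a smooth path of
symplectic forms. Their cohomology classes make up an open connected
cone
\[
 \CC(M,\o) \subset H^2(M;\R),
\]
the {\em deformation cone}. The problem is to locate its boundary.

There are two familiar restrictions: the volume stays positive, and so
does the area of any holomorphic curve which cannot be deformed away.
Call a nonzero class $A \in H_2(M;\Z)$ {\em persistent} if, for every
form deformation equivalent to $\o$ and every almost complex structure
$J$ tamed by it, $A$ is represented by a stable $J$-holomorphic map of
some genus. Let $\PP(M,\o)$ be the connected component of $[\o]$ in
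the set of classes $a$ such that
\begin{itemize}
\item $\int_M a^n > 0$;
\item $\langle p^*a,A \rangle > 0$ for every finite covering $p:
\tilde{M} \rightarrow M$, and every persistent class $A$ of
$(\tilde{M},p^*\o)$.
\end{itemize}
Then $\CC(M,\o) \subset \PP(M,\o)$.

\begin{remark}
A nonzero class which carries a nontrivial Gromov--Witten invariant is
persistent, whatever the genus and the insertions. Hence $\PP$ takes
into account the area inequalities from all such invariants, and its
definition does not depend on how they are constructed.
\end{remark}

For a fixed compact K{\"a}hler manifold, the K{\"a}hler cone is a
component of the set of $(1,1)$-classes that are positive on all
subvarieties \cite{demailly-paun}. The search for a symplectic
counterpart has been most successful in dimension four, where Taubes'
curves can be used for inflation (see \cite{li} for a survey). Work of
McDuff \cite{mcduff}, Biran \cite{biran} and Li--Liu \cite{li-liu}
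gives:

\begin{theorem}
If $M$ is a closed symplectic four-manifold with $b^+ = 1$, then
$\CC(M,\o) = \PP(M,\o)$.
\end{theorem}

Much less is understood in higher dimensions, and one expects more
flexibility there. Already on $\CP{1}$-bundles over $\CP{2}$, there
are symplectic forms whose classes are out of reach of K{\"a}hler
geometry \cite{lindsay-panov}. Packings of a ball by balls, in
dimension at least six, are restricted only by volume and by Gromov's
two-ball inequality; this was conjectured in \cite{siegel-yao} and
proved in \cite{openai}. As far as we know, every restriction on $\CC$
found so far in those dimensions comes from volume or from closed
holomorphic curves. This leads to the symplectic Nakai--Moishezon
problem:

\begin{question} \label{q:main}
Is $\CC(M,\o) = \PP(M,\o)$ whenever $\dim M \geq 6$?
\end{question}

We will show that the answer is negative in every such dimension, by
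computing both cones for a family of projective manifolds. Let $T =
\R^4/\Z^4$, with its usual orientation. For $v,w \in H^2(T;\R)$ we
write $v \cdot w = \int_T v \wedge w$ and $v^2 = v \cdot v$. Take $r
\geq 1$, and a complex line bundle $L \rightarrow T$ with $c_1(L)^2 =
m > 0$. The manifold
\begin{equation} \label{eq:x}
 X = \mathbb{P}(L \oplus L^{-1} \oplus \C^{r-1})
 \stackrel{\pi}{\longrightarrow} T
\end{equation}
has dimension $2n$, where $n = r+2$. Each class in $H^2(X;\R)$ can be
written uniquely as $\lambda\tau + \pi^*v$, with $\tau = c_1(\OO(1))$.
Equip $X$ with a standard symplectic form, meaning one given by the
usual coupling construction with small fibres; see (1a).

\begin{theorem} \label{th:main}
For the manifolds \eqref{eq:x},
\begin{align*}
 \CC &= \{ \lambda\tau + \pi^*v \;:\; \lambda > 0, \;\; v^2 > 0 \}, \\
 \PP &= \Big\{ \lambda\tau + \pi^*v \;:\; \lambda > 0, \;\;
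 {\textstyle\binom{n}{2}}\, v^2 > -m\lambda^2 \Big\}.
\end{align*}
In particular, $\PP \setminus \CC$ has nonempty interior.
\end{theorem}

Thus the deformation cone ends at a quadric, along which the volume
and the areas of all persistent curves are still positive. One point
of that quadric is of special interest. We have $c_1(X) = (r+1)\tau$,
and so:

\begin{cor} \label{th:fano}
The class $c_1(X)$ lies in $\PP$, and is a limit of classes in $\CC$.
Nevertheless, no form deformation equivalent to a standard one has
$[\o] = c_1(X)$.
\end{cor}

It is an open problem whether a symplectic six-manifold with $[\o] =
c_1$ must be a Fano threefold \cite{fine-panov}. Since $b_1(X) = 4$, a
positive answer to Question \ref{q:main} would have produced a
counterexample. We do not settle that problem. Our argument concerns
one deformation class, and leaves open whether $X$ carries a monotone
form in some other one. It also depends on the fundamental group, so
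Question \ref{q:main} remains open for simply connected manifolds.

The obstruction comes from non-contractible periodic orbits. To a form
in the class $\tau + \pi^*v$, and to $\gamma \in \pi_1(X) = \Z^4$, we
associate the Floer homology of a symplectic isotopy with flux
$\iota_\gamma v$, built from orbits in the class $\gamma$. In general,
Floer homology changes when the symplectic form is deformed; the
squared Dehn twists of \cite{seidel-lectures} are examples. Our choice
of flux is the one which makes the theory monotone, and this will turn
out to make it deformation invariant. For a standard form, the group
is nonzero. If $\iota_\gamma v = 0$, the isotopy can be taken to be
constant, and the group vanishes.

Several of the ingredients have a history. Floer homology for nonzero
flux was studied by L\^e and Ono \cite{le-ono}, and non-contractible
orbits, among others, by Biran, Polterovich and Salamon \cite{bps}.
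The use of monotonicity on tori follows \cite{seidel-mcg}. Controlling
continuation maps for a varying symplectic form by means of a
quadratic isoperimetric inequality is an idea of Bae and Frauenfelder
\cite{bae-frauenfelder}. The closest earlier result that we know of is
the stability of symplectic loops under deformation, used by Lalonde,
McDuff and Polterovich \cite{lmp}; Remark \ref{th:no-loop} explains
why it does not apply to $X$.

\section{Standard forms and first properties}

\subsection{}
The bundle $V = L \oplus L^{-1} \oplus \C^{r-1}$ has structure group
$SU(r+1)$, and $\int_T c_2(V) = -m$. We need two facts about such
bundles over a closed oriented four-manifold: they are classified by
$c_2$, and they are trivial on the complement of any open ball. In
particular, $X$ depends only on $r$ and on the even integer $m$. We
have $\pi_1(X) = \Z^4$, and $\pi_2(X) \cong \Z$ is generated by a line
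in a fibre. The relation $\tau^{r+1} = -\pi^*c_2(V)\,\tau^{r-1}$ gives
\begin{equation} \label{eq:volume}
 \int_X (\lambda\tau + \pi^*v)^n =
 \lambda^r \Big( m\lambda^2 + {\textstyle\binom{n}{2}}\, v^2 \Big).
\end{equation}
From now on, classes in $H^2(T;\R)$ are identified with constant
two-forms.

An $SU(r+1)$-connection $\nabla$ on $V$ induces a connection on
$\OO(1)$, whose Chern form $\tau_\nabla$ represents $\tau$. This is
the coupling form \cite{gls}. It restricts to the Fubini--Study form
on each fibre. The horizontal and vertical subspaces are orthogonal
with respect to it, and at the point given by a unit vector $z \in V$,
its horizontal part is $-\frac{i}{2\pi}\langle F_\nabla z,z \rangle$.
Consider
\begin{equation} \label{eq:standard}
 \lambda\tau_\nabla + \pi^*v, \qquad \lambda > 0, \;\; v^2 > 0.
\end{equation}
We call such a form {\em standard} if it is symplectic, and remains so
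when $\lambda$ is replaced by any smaller positive number. For given
$(\nabla,v)$, this holds when $\lambda$ is small. Since the space of
pairs $(\nabla,v)$ is connected, all standard forms lie in a single
deformation class, denoted by $\DD$. That class contains K{\"a}hler
forms, as one sees by making $T$ into an abelian surface polarized by
$L$.

Forms in $\DD$ have first Chern class $(r+1)\tau$. They also have
$\lambda > 0$, because \eqref{eq:volume} vanishes for $\lambda = 0$.
We say that $\o \in \DD$ is {\em normalized} if $\lambda = 1$. Any
path in $\DD$ can be rescaled to consist of normalized forms.

\subsection{}
The second half of Theorem \ref{th:main} reflects a shortage of
holomorphic curves.

\begin{lemma} \label{th:persistent}
In any finite covering of $X$, each persistent class is a positive
multiple of the class of a line in a fibre.
\end{lemma}

\proof Choose a constant complex structure $J_T$ on $T$, inducing the
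given orientation, for which there are no nonzero rational classes of
type $(1,1)$. Then neither $T$ nor any of its finite coverings
contains a closed holomorphic curve. Let $v$ be a constant K{\"a}hler
form for $J_T$. Define $J$ on $X$ to be the lift of $J_T$ on the
horizontal subspaces, and the usual complex structure on the fibres.
For small $\lambda$, this is tamed by \eqref{eq:standard}. Connected
finite coverings of $X$ are pulled back from $T$. In any of them, a
stable $J$-holomorphic map projects to a constant map, hence lies in a
fibre. \qed

Therefore, a class with $\lambda > 0$ is positive on all persistent
classes. The subset of $\{\lambda > 0\}$ where \eqref{eq:volume} is
positive is connected, since its slices $\{\lambda = const\}$ are
star-shaped about $v = 0$. The volume vanishes along $\lambda = 0$, so
this subset is all of $\PP$, as claimed.

\subsection{}
Next we construct symplectic forms. The point is that $V$ can be split
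into line bundles in many ways, and the splitting can be adapted to
$v$.

\begin{lemma} \label{th:lattice}
Let $m = 2k$ be a positive even integer. For every $v \in H^2(T;\R)$
with $v^2 > 0$, there is an $\ell \in H^2(T;\Z)$ such that $\ell^2 =
m$ and $(v \cdot \ell)^2 < m\, v^2$.
\end{lemma}

\proof Take a basis $e_1,e_2,e_3,f_1,f_2,f_3$ of $H^2(T;\Z)$ with $e_i
\cdot f_j = \delta_{ij}$ and $e_i \cdot e_j = f_i \cdot f_j = 0$.
Suppose first that the three numbers $v \cdot e_i$ are linearly
independent over $\Q$. The classes $\ell = f_1 + ke_1 + ae_2 + be_3$,
for $a,b \in \Z$, all have square $2k$, and $v \cdot \ell$ can be made
arbitrarily small.

Otherwise, after changing the $e_i$ by an element of $GL_3(\Z)$ and
the $f_i$ by the dual one, we have $v \cdot e_1 = 0$. Let $N$ be the
even unimodular lattice spanned by $e_2,e_3,f_2,f_3$. Then $v = ce_1 +
v'$ with $v' \in N \otimes \R$ and $(v')^2 = v^2$. For $w \in N$, the
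class
\[
 \ell = f_1 + w + (k - w^2/2)\,e_1
\]
satisfies $\ell^2 = 2k$ and $v \cdot \ell = c + v' \cdot w$. If the
subgroup $v' \cdot N \subset \R$ is dense, we are done. If not, it
equals $g\Z$ for some $g > 0$. Then $v'/g$ is an element of $N$ with
positive square, so $v^2 \geq 2g^2$. A suitable $w$ gives $|v \cdot
\ell| \leq g/2$, and hence $(v \cdot \ell)^2 \leq v^2/8$. \qed

\begin{prop} \label{th:existence}
Every class $\lambda\tau + \pi^*v$ with $\lambda > 0$ and $v^2 > 0$ is
represented by a standard form.
\end{prop}

\proof Take $\ell$ as in the Lemma, and a line bundle $L'$ with a
connection whose Chern form is the constant form $\ell$. Since the
second Chern classes agree, $V \cong L' \oplus (L')^{-1} \oplus
\C^{r-1}$. For the resulting connection $\nabla$, the horizontal part
of \eqref{eq:standard} is everywhere of the form $v + t\ell$ with $t
\in \R$. The inequality $(v \cdot \ell)^2 < v^2\ell^2$ says that all
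these forms are nondegenerate. Hence \eqref{eq:standard} is symplectic
for all $\lambda > 0$. \qed

\begin{remark}
Some of these classes are not K{\"a}hler for any complex structure.
For $r = 1$ and $v^2 = m\lambda^2$, the product of $\lambda\tau +
\pi^*v$ and $\lambda\tau - \pi^*v$ is zero, so the hard Lefschetz
theorem fails on $H^2$.
\end{remark}

It remains to show that a deformation cannot leave the region $v^2 >
0$.

\section{Floer homology and flux}

\subsection{}
Fix a primitive $\gamma \in \Z^4$. Let $\LL$ be the space of smooth
loops $x: S^1 = \R/\Z \rightarrow X$ in the free homotopy class
$\gamma$. For such a loop we can write
\begin{equation} \label{eq:y}
 \pi(x(t)) = t\gamma + y(t),
\end{equation}
where $y: S^1 \rightarrow \R^4$ is unique up to adding a constant in
$\Z^4$.

Let $\o \in \DD$ be normalized, with class $\tau + \pi^*v$. Nothing is
assumed about the sign of $v^2$. Given $H: S^1 \times X \rightarrow
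\R$, define a time-dependent symplectic vector field $Z_t$ by
\begin{equation} \label{eq:z}
 \iota_{Z_t}\o = \pi^*(\iota_\gamma v) + dH_t.
\end{equation}
Its one-periodic orbits in $\LL$ are the zeros of the closed one-form
\[
 \alpha_x(\xi) = \int_{S^1} \o(\dot{x} - Z_t,\xi)\, dt.
\]
Write $\o = \sigma + \pi^*v$, so that $[\sigma] = \tau$. For any
constant two-form $w$, put
\[
 Q_w(x) = \frac{1}{2} \int_{S^1} w(\dot{y},y)\, dt.
\]
This does not change when a constant is added to $y$, hence is a
function on $\LL$. Its derivative is $dQ_w(\xi) = \int
w(\dot{y},\pi_*\xi)\,dt$. Therefore
\begin{equation} \label{eq:alpha}
 \alpha_x(\xi) = \int_{S^1} \sigma(\dot{x},\xi)\,dt +
 d\Big( Q_v(x) - \int_{S^1} H_t(x(t))\,dt \Big)(\xi).
\end{equation}
A loop in $\LL$ is a map $u: S^1 \times S^1 \rightarrow X$, and
\eqref{eq:alpha} shows that
\begin{equation} \label{eq:monotone}
 -\int \alpha(\partial_s u)\, ds = \langle \tau,[u] \rangle =
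 \frac{1}{r+1} \langle c_1(X),[u] \rangle.
\end{equation}
The class $v$ has dropped out; this is the reason for our choice of
flux.

Take a family $J = (J_t)$ of $\o$-tame almost complex structures, and
consider Floer's equation
\begin{equation} \label{eq:floer}
 \partial_s u + J_t(\partial_t u - Z_t) = 0, \qquad
 \lim_{s \rightarrow \pm\infty} u(s,\cdot) = x_\pm \in \LL.
\end{equation}
The energy of a solution is $E(u) = \iint \o(\partial_s
u,J_t\partial_s u) = -\int \alpha(\partial_s u)\,ds$. The Fredholm
indices of two cylinders with the same limits differ by twice the
Chern number of the torus which they form. By \eqref{eq:monotone},
\begin{equation} \label{eq:energy-index}
 E(u) - \frac{\ind(u)}{2r+2} \quad
 \text{depends only on $x_-$ and $x_+$.}
\end{equation}
Moreover, each nonconstant pseudo-holomorphic sphere has Chern number
at least $r+1 \geq 2$. This puts us in the setting of monotone Floer
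theory \cite{floer,dostoglou-salamon,fhs}, from which we use the
following facts.
\begin{itemize}
\item
For generic $H$, all one-periodic orbits in $\LL$ are nondegenerate.
For any such $H$ and generic $J$, all solutions of \eqref{eq:floer}
are regular. We then call $(H,J)$ a regular pair.
\item
For a regular pair, there are finitely many solutions of index one up
to translation. Counting them mod $2$ defines a differential
$\partial$, going from $x_-$ to $x_+$, on the $\Z/2$-vector space
generated by the orbits.
\item
Up to isomorphism, the homology of this complex is independent of
$(H,J)$.
\end{itemize}
We denote that homology by $HF(\o,\gamma)$. It is a direct summand of
the fixed point Floer homology of the time-one map of $Z_t$.

\subsection{}
Our obstruction rests on two statements about these groups.

\begin{prop} \label{th:invariance}
The dimension of $HF(\o,\gamma)$ is the same for all normalized $\o
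\in \DD$.
\end{prop}

\begin{prop} \label{th:nonzero}
For each primitive $\gamma$, there is a normalized standard form $\o$
with $\dim HF(\o,\gamma) \geq 12(r+1)$.
\end{prop}

The first is proved in (2c), and the second in Section
\ref{sec:cylinders}. We begin with their consequences.

\begin{cor} \label{th:orbits}
Let $\o \in \DD$ be a form in the class $\tau + \pi^*v$, and $\gamma
\in \Z^4$ a primitive vector. For every $H$, the vector field
\eqref{eq:z} has a one-periodic orbit in the class $\gamma$. In
particular, $\iota_\gamma v \neq 0$.
\end{cor}

\proof If there were no orbits, $H$ would be vacuously nondegenerate,
and $HF(\o,\gamma)$ would vanish, contrary to the two Propositions. If
$\iota_\gamma v = 0$, the choice $H = 0$ gives $Z_t = 0$, which has no
non-contractible orbits. \qed

\proof[Proof of Theorem \ref{th:main}] We computed $\PP$ in (1b), and
Proposition \ref{th:existence} gives one inclusion for $\CC$. Suppose
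that the other one fails. Since $\CC$ is a connected cone contained in
$\{\lambda > 0\}$, it then contains a class $\tau + \pi^*v$ with $v^2
= 0$. The form $v$ is degenerate, so its kernel contains a line in
$\R^4$. Rational lines are dense, hence there are $g \in GL_4(\R)$
arbitrarily close to the identity such that the kernel of $g^*v$
contains a primitive integer vector. Because $\CC$ is open, $\tau +
\pi^*(g^*v) \in \CC$ for such $g$. This contradicts Corollary
\ref{th:orbits}. \qed

\begin{remark} \label{th:no-loop}
For the trivial bundle, translation by $t\gamma$ is a loop of
symplectomorphisms, and one could obtain Corollary \ref{th:orbits} by
following that loop through the deformation as in \cite{lmp}. On $X$
there is not even a loop of diffeomorphisms whose orbits represent
$\gamma$. It would induce a derivation $\delta$ of $H^*(X;\R)$ of
degree $-1$, with $\delta a = a(\gamma)$ for $a \in H^1$. We have
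$a\tau^{n-1} = 0$ by the relation in (1a), so applying $\delta$ to
$a\tau^n = 0$ gives $a(\gamma)\tau^n = 0$. But $\int_X \tau^n = m \neq
0$.
\end{remark}

\subsection{}
We now prove Proposition \ref{th:invariance}. It is enough to compare
a normalized form $\o_0 \in \DD$ with all sufficiently close
normalized forms $\o_1$. Fix an $\o_0$-compatible almost complex
structure $J_*$, and use the associated metric for all norms. If
$\o_1$ is close to $\o_0$ and $J$ is close to $J_*$, then
\begin{equation} \label{eq:tame}
 \o(\xi,J\xi) \geq {\textstyle\frac{1}{2}}|\xi|^2, \qquad
 |J\xi| \leq 2|\xi|
\end{equation}
for every $\o$ on the segment from $\o_0$ to $\o_1$. We use only such
$J$.

Choose regular pairs $(H^0,J^0)$ and $(H^1,J^1)$ for the two forms,
and let $\alpha_0,\alpha_1$ be the associated one-forms on $\LL$.
Write $\o_1 - \o_0 = \pi^*w + d\beta$, with $w$ constant. By
\eqref{eq:alpha}, $\alpha_1 - \alpha_0 = dD$ for the function
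\[
 D(x) = Q_w(x) - \int_{S^1} x^*\beta -
 \int_{S^1} (H^1_t - H^0_t)(x(t))\,dt.
\]
Wirtinger's inequality gives $|Q_w(x)| \leq \frac{1}{4\pi} |w|\,
\|\dot{y}\|_{L^2}^2$. Therefore
\begin{equation} \label{eq:isoperimetric}
 |D(x)| \leq C\,|w|\,\|\dot{x}\|_{L^2}^2 + c\,(1 + \|\dot{x}\|_{L^2}).
\end{equation}
Here $C$ depends only on the metric. The letter $c$ stands for
constants which may depend on all the choices made so far.

Let $\rho: \R \rightarrow [0;1]$ be a smooth function which equals $0$
or $1$ near each end, such that $|\rho'| \leq 2$, and such that the
support $I$ of $\rho'$ has measure at most $2$. Interpolate linearly,
with parameter $\rho(s)$, between the two symplectic forms, and also
between the two right hand sides of \eqref{eq:z}. This defines forms
$\o_s$ and vector fields $Z_{s,t}$, whose associated one-form on $\LL$
is $\alpha_0 + \rho(s)\,dD$. Choose a generic family $J_{s,t}$ which
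agrees with the appropriate $J^i$ near each end, and consider
\begin{equation} \label{eq:continuation}
 \partial_s u + J_{s,t}(\partial_t u - Z_{s,t}) = 0.
\end{equation}
Set $E(u) = \iint \o_s(\partial_s u,J_{s,t}\partial_s u)$. For a
solution with limits $x_\pm$, integration by parts gives
\begin{equation} \label{eq:energy}
 E(u) = -\int \alpha_0(\partial_s u)\,ds
 - \Big[\rho(s) D(u(s,\cdot))\Big]_{-\infty}^{+\infty}
 + \int \rho'(s)\, D(u(s,\cdot))\,ds.
\end{equation}
By \eqref{eq:monotone}, the first term is determined by $x_\pm$ and
$\ind(u)$. The second is determined by $x_\pm$. For the third,
\eqref{eq:tame} and \eqref{eq:continuation} imply that
\[
 \int_I \|\partial_t u\|_{L^2(S^1)}^2\, ds \leq 16\,E(u) + c.
\]
With \eqref{eq:isoperimetric}, it follows that the third term is at
most $32\,C\,|w|\,E(u) + c\,(1 + E(u)^{1/2})$. We may assume that
$\o_1$ is so close to $\o_0$ that $32\,C\,|w| \leq 1/2$. Then
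\eqref{eq:energy} bounds $E(u)$ in terms of $\ind(u)$, uniformly in
$\rho$.

This bound is the only place where the change of symplectic form
matters. Once it is available, Gromov--Floer compactness applies.
Sphere bubbles absorb index at least $4$, hence do not occur for
moduli spaces of dimension at most one. Functions $\rho$ going from
$0$ to $1$, and from $1$ to $0$, therefore define chain maps in both
directions. To see that their composition is chain homotopic to the
identity, use a family $\rho_R$, $R \geq 0$, which starts with $\rho_0
= 0$, and which for large $R$ rises from $0$ to $1$ on $[-R-1;-R]$ and
falls back on $[R;R+1]$. The energy bound holds uniformly in $R$, so
the usual gluing argument \cite[Section 3.4]{salamon} goes through.
The family $1 - \rho_R$ takes care of the other composition. Hence
$HF(\o_0,\gamma) \cong HF(\o_1,\gamma)$. \qed

\section{Pseudo-holomorphic cylinders over the torus}
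\label{sec:cylinders}

\subsection{}
This section contains the proof of Proposition \ref{th:nonzero}. We
will concentrate the curvature of $V$ in a small ball, and arrange
that the trajectories starting at most of the generators never meet
that ball. This is a simple substitute for a Floer-theoretic
Leray--Serre spectral sequence (compare \cite{oancea}). The analytic
input is one linear estimate.

\begin{lemma} \label{th:linear}
There is a constant $C_0$ with the following property. Let $y: \R
\times S^1 \rightarrow \C^2$ be smooth, and write $y = \bar{y}(s) +
y^\perp(s,t)$, where $\bar{y}$ is the average over $t$. If $y^\perp$
and $\eta = \partial_s y + i\,\partial_t y$ are bounded, then
$\|y^\perp\|_\infty \leq C_0 \|\eta\|_\infty$.
\end{lemma}

\proof With $z = s+it$, put $G(z) = 1/(e^{2\pi z}-1)$ for $s > 0$, and
$G(z) = e^{2\pi z}/(e^{2\pi z}-1)$ for $s < 0$. This function has a
singularity of order $1/|z|$ and decays exponentially, so it is
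integrable on the cylinder. Expanding in Fourier modes, one sees that
$G \ast \eta$ has zero average over each circle, and that $(\partial_s
+ i\,\partial_t)(G \ast \eta) = \eta^\perp$. Thus $y^\perp - G \ast
\eta$ is bounded and holomorphic with zero averages, hence vanishes.
Take $C_0 = \|G\|_{L^1}$. \qed

\subsection{}
Choose an oriented basis of $\Z^4$ in which $\gamma = (1,0,0,0)$. Let
$v_0 = dy_1 \wedge dy_2 + dy_3 \wedge dy_4$, and let $J_0$ be the
complex structure which identifies $\R^4$ with $\C^2$. Define
functions on $T$ by
\[
 g(y) = \cos 2\pi y_2 + \cos 2\pi y_3 + \cos 2\pi y_4, \qquad
 f(y) = g(y) + {\textstyle\frac{1}{4}} \cos 2\pi y_1.
\]
Then $f$ is a Morse function with $16$ critical points, and its
gradient flow is Morse--Smale. Two of the critical points have $f \geq
11/4$. The other fourteen have $f \leq 5/4$, and we call them {\em
low}. Any two critical points of adjacent index are joined by either
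zero or two flow lines.

Take an open ball $B \subset T$ whose closure lies in $\{11/4 < g <
3\}$. Since $g$ is invariant under translation in the direction of
$\gamma$, the tube $B + \R\gamma$ is contained in $\{f > 5/2\}$, and
its closure contains no critical point of $f$. Trivialize $V$ over $T
\setminus B$, and choose $\nabla$ to be the product connection there.

On $\CP{r}$, let $h_0$ be a small multiple of $\sum_j j|z_j|^2/|z|^2$.
Its one-periodic orbits are the $r+1$ critical points. They are
nondegenerate, and their indices all have the same parity. Choose a
family $(j_t)$ of compatible almost complex structures on $\CP{r}$
which is regular for $h_0$. Then every non-stationary Floer trajectory
for $(h_0,j_t)$ has positive even index.

Using the trivialization, regard $h_0$ and $j_t$ as defined on the
fibres over $T \setminus B$. Extend them to a function $h$ on $X$, and
to compatible almost complex structures on all the fibres. For a small
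$\epsilon > 0$ and a large $K$, set
\[
 \o = \tau_\nabla + K\pi^*v_0, \qquad
 H_t(x) = -K\epsilon\, f(\pi(x) - t\gamma) + h(x).
\]
Let $J_t$ be the direct sum of the horizontal lift of $J_0$ and of the
structures just chosen on the fibres. When $K$ is large, $\o$ is a
normalized standard form and tames $J_t$.

On a horizontal subspace, $\o$ equals $Kv_0 + O(1)$, and the right
hand side of \eqref{eq:z} equals $K(\iota_\gamma v_0 - \epsilon\, df)
+ O(1)$. Since the horizontal and vertical subspaces are
$\o$-orthogonal,
\[
 \pi_* Z_t = \gamma + \epsilon J_0 (\mathrm{grad}\, f)(\pi(x) - t\gamma)
 + O(1/K)
\]
uniformly on $S^1 \times X$. The error term is zero over $T \setminus
B$. Having chosen $\epsilon$, we take $K$ so large that the error is
at most $\epsilon^2$. Let $u$ be a solution of Floer's equation, and
define $y: \R \times S^1 \rightarrow \R^4$ by $\pi \circ u = t\gamma +
y$, as in \eqref{eq:y}. Because $\pi$ is $(J_t,J_0)$-holomorphic,
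\begin{equation} \label{eq:base}
 \partial_s y + J_0\,\partial_t y = -\epsilon\,(\mathrm{grad}\, f)(y) + e,
 \qquad |e| \leq \epsilon^2.
\end{equation}
Note that the bound on $e$ does not involve any derivatives of $u$.

\subsection{}
Suppose that $u$ either converges to periodic orbits at both ends, or
is independent of $s$. Then $y^\perp$ is bounded. Lemma
\ref{th:linear}, and averaging \eqref{eq:base} over $t$, yield
\begin{equation} \label{eq:average}
 \|y^\perp\|_\infty = O(\epsilon), \qquad
 \frac{d\bar{y}}{ds} = -\epsilon\,(\mathrm{grad}\, f)(\bar{y}) + O(\epsilon^2),
\end{equation}
with constants that depend only on $f$. In the rest of the argument,
$\epsilon$ is assumed to be sufficiently small in terms of $f$.

\begin{lemma} \label{th:product}
Suppose that $y$ avoids the tube $B + \R\gamma$, and that $\partial_t
y$ is bounded. Then $u$ corresponds to a pair consisting of a flow
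line of $-\epsilon\,\mathrm{grad}\, f$ and a Floer trajectory for
$(h_0,j_t)$, either of which may be stationary. If the limits $x_\pm$
are given by critical points of $f$ and $h_0$, then $u$ is regular,
and its index is the sum of those of its two components.
\end{lemma}

\proof The map $u$ stays over $T \setminus B$, where all the data are
products. Hence the equation decouples, and $e = 0$. Differentiate
\eqref{eq:base} with respect to $t$, and apply Lemma \ref{th:linear}
to $\partial_t y$, which has zero averages. The outcome is
\[
 \|\partial_t y\|_\infty \leq
 C_0\,\epsilon\, \|\mathrm{Hess}\, f\|_\infty \|\partial_t y\|_\infty,
\]
so that $\partial_t y = 0$. The linearized operator is the direct sum
of the one for the fibre component, which is onto, and of $\partial_s
+ J_0\partial_t + \epsilon\,\mathrm{Hess}\, f(y(s))$. The latter
preserves the splitting into $t$-independent functions and those with
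zero averages. On the first summand it is the operator from Morse
theory, which is onto. On the second it is a small perturbation of an
invertible operator. (This is a flat version of the argument in
\cite{salamon-zehnder}.) \qed

\begin{lemma} \label{th:generators}
There are exactly $16(r+1)$ one-periodic orbits of $Z_t$ in $\LL$, one
for each pair of critical points of $f$ and $h_0$. All of them are
nondegenerate.
\end{lemma}

\proof Regard an orbit as a solution which is independent of $s$. By
\eqref{eq:average}, $|\mathrm{grad}\, f(\bar{y})| = O(\epsilon)$, so
$y$ stays close to a critical point, and avoids the tube. Lemma
\ref{th:product} shows that $y$ is constant and equal to that critical
point, and that the fibre component is an orbit of $h_0$. Conversely,
each pair of critical points gives an orbit. Nondegeneracy follows
from the product structure, since $\epsilon f$ is a small Morse
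function. \qed

We call an orbit {\em low} if the corresponding critical point of $f$
is low. There are $14(r+1)$ such orbits.

\begin{lemma} \label{th:confinement}
Let $u$ be a non-stationary solution of \eqref{eq:floer} for $(H,J)$,
such that $x_-$ is low. Then $x_+$ is low, $u$ is regular, and
$\ind(u) \geq 1$. Moreover, for a low $x_-$ and any $x_+$, the number
of solutions of index one, up to translation, is even.
\end{lemma}

\proof The gradient of $f$ is bounded away from zero on the level set
$\{f = 2\}$. By \eqref{eq:average}, the function $f(\bar{y}(s))$
therefore has negative derivative whenever its value is $2$. Its limit
as $s \rightarrow -\infty$ is at most $5/4$, so it is always less than
$2$. Hence $x_+$ is low, and $f(y) < 2 + O(\epsilon) < 5/2$
everywhere. In particular $y$ avoids the tube. Because $u$ converges
at both ends, $\partial_t y$ is bounded, and Lemma \ref{th:product}
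applies. This proves regularity, and with it $\ind(u) \geq 1$.

A non-stationary fibre component has index at least two. Hence a
solution of index one consists of a flow line between critical points
of $f$ of adjacent index, together with a constant in the fibre.
Conversely, any such flow line which starts at a low critical point
stays in $\{f \leq 5/4\}$, and gives a solution. These flow lines come
in pairs. \qed

\subsection{}
The pair $(H,J)$ need not be regular, since we have no control over
the trajectories which start at the remaining orbits. Take a sequence
$J^\nu \rightarrow J$ such that each $(H,J^\nu)$ is regular. We claim
that for large $\nu$, the resulting differential vanishes on all low
orbits.

Consider a sequence of solutions for $J^\nu$, of index one, with fixed
limits $x_\pm$ of which $x_-$ is low. Their energy is constant, by
\eqref{eq:energy-index}. A subsequence converges to a broken
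trajectory for $J$, possibly with sphere bubbles. The indices of the
pieces, together with twice the Chern numbers of the bubbles, add up
to one. Applying Lemma \ref{th:confinement} to the pieces in turn, we
see that each of them starts at a low orbit, and has index at least
one unless it is stationary. The bubbles have positive Chern numbers.
Consequently there are no bubbles, and the limit is a single
trajectory of index one. That trajectory is regular, so the implicit
function theorem identifies the index one solutions for $J^\nu$ with
those for $J$, provided that $\nu$ is large. Their number is even by
Lemma \ref{th:confinement}, which proves the claim.

We now have a Floer complex of dimension $16(r+1)$, whose differential
vanishes on a subspace of dimension $14(r+1)$. The rank of $\partial$
is thus at most $2(r+1)$, and
\[
 \dim HF(\o,\gamma) = 16(r+1) - 2\,\mathrm{rank}(\partial)
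 \geq 12(r+1).
\]
This proves Proposition \ref{th:nonzero}, and completes the proof of
Theorem \ref{th:main}.

\end{document}
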